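\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\ra{\rightarrow}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\rH{{\mathrm H}}
\def\rN{{\mathrm N}}
\def\sB{{\mathsf B}}
\def\sH{{\mathsf H}}
\def\sN{{\mathsf N}}
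\def\rk{{\mathrm{rk}}}
\def\eff{\mathrm{eff}}
\def\Pic{\mathrm{Pic}}
\def\NS{\mathrm{NS}}

\title[Manin's conjecture for almost Fano surfaces]
{Balanced line bundles and the failure of Manin's conjecture for almost Fano surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a variety with big anticanonical class and Picard rank $\rho$, Manin's conjecture
predicts about $\sB\log(\sB)^{\rho-1}$ rational points of height at most $\sB$ outside a
suitable thin set. We disprove this for smooth rational surfaces with finitely generated
Cox ring. On one such surface over $\bQ$, the complement of every thin set has more than
$\sB\log(\sB)^A$ points, for every $A$. On a second surface the anticanonical class is
balanced, no cover has larger invariants, and the geometric exceptional set is not Zariski
dense. The conjecture nevertheless fails for it, outside every thin set, over all
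sufficiently large number fields. Here the excess comes from ranks of elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Fix a number field $F$ and a smooth projective rationally connected variety $X$ over $F$
with many rational points. Suppose that $-K_X$ is big, so that $X$ is {\em almost Fano}
in the sense of Peyre \cite{Peyre03}. An adelic metrization of $-K_X$ gives a height $\sH$,
and for $U\subset X(F)$ we put
$$
\sN(U,\sB)=\#\{x\in U \,\mid\, \sH(x)\le \sB\}.
$$
The conjecture of Manin \cite{FMT}, \cite{BM}, as amended in \cite{Peyre03}, asserts:
\begin{quote}
Asymptotic Formula: for some thin set $\Omega\subset X(F)$ and some $c>0$,
$$
\sN(X(F)\setminus \Omega,\sB)\sim c\,\sB\log(\sB)^{\rk\,\Pic(X)-1},\qquad \sB\ra\infty .
$$
\end{quote}
Closed sets $\Omega$ do not suffice \cite{BT-cubic}, even for surfaces \cite{Gao}.
There is good reason to allow $-K_X$ to be merely big. This is the natural generality for
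toric varieties \cite{BT-toric}, for equivariant compactifications of vector groups
\cite{CLT}, and for the compactifications of groups and homogeneous spaces treated
recently in \cite{TBTT}.

Which points have to be removed? A subvariety or a cover $f:Y\ra X$ is expected to carry about
$\sB^{a}\log(\sB)^{b-1}$ points, where $a$ and $b$ are geometric invariants of $(Y,-f^*K_X)$,
recalled in Section~\ref{sect:general}. Hassett, Tanimoto, and Tschinkel \cite{HTT} call
$-K_X$ {\em balanced} if, away from a proper closed subset, these invariants are smaller
for subvarieties than for $X$. Lehmann, Sengupta, and Tanimoto \cite{LST} took covers into
account as well, and collected the offending points into a {\em geometric exceptional set}.
Behind this line of work stands the following expectation:
\begin{quote}
Geometric Principle: the Asymptotic Formula can be spoiled only by subvarieties and covers
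with large invariants. If these are confined to a thin set, the formula holds.
\end{quote}
When $-K_X$ is nef and big, the geometric exceptional set is thin \cite{LST}.
Without nefness it need not be. Lehmann and Tanimoto \cite{LT} have constructed a
rational almost Fano threefold containing infinitely many surfaces with $a>1$, which no
thin set can remove. It is a $\bP^1$-bundle over a surface with
infinitely many $(-1)$-curves.

Three questions remain. Does the Asymptotic Formula hold for surfaces, where only finitely many
curves have $a>1$? Does it hold when the effective cone, or even the Cox ring, is finitely
generated? And does it hold when geometry presents no obstruction at all?
We answer all three in the negative.

\begin{theo}
\label{thm:main1}
There is a smooth projective rational surface $X'$ over $\bQ$, with big anticanonical class
and finitely generated Cox ring, with the following property. For every number field $F$,
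every anticanonical height, and every thin set $\Omega\subset X'(F)$,
\begin{equation}
\label{eqn:super}
\sN(X'(F)\setminus\Omega,\sB)\ \ge\ \sB\,
\exp\left(\exp\left(\frac{\log\log \sB}{3\log\log\log \sB}\right)\right)
\end{equation}
for all large $\sB$. In particular, this number eventually exceeds $\sB\log(\sB)^A$, for every $A$.
\end{theo}

The bound persists under open conditions at any finite set of finite places.
Products with projective spaces give counterexamples in every dimension $\ge 2$.
The invariants $b$ of the covers of $X'$ are unbounded (Example~\ref{exam:lattes}), so this
failure is still visible in geometry. Our second result is that the Geometric Principle
itself is false for almost Fano varieties.

\begin{theo}
\label{thm:main2}
There are a smooth projective rational surface $X$ over $\bQ$, with big anticanonical class,
finitely generated Cox ring, and $\Pic(X)=\Pic(X_{\bar\bQ})$ of rank $12$,
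a closed subset $Z\subsetneq X$, and a number field $F_0$ such that:
\begin{enumerate}
\item $-K_X$ is balanced. Every generically finite $f:Y\ra X$ with image not contained in $Z$
satisfies
$$
(a(Y,-f^*K_X),b(Y,-f^*K_X))\le (1,12)
$$
in the lexicographic order. Over every number field, the geometric exceptional set lies in $Z$.
\item For every number field $F\supset F_0$, every anticanonical height, and every thin set
$\Omega\subset X(F)$,
$$
\sN(X(F)\setminus\Omega,\sB)\ \gg\ \frac{\sB\log(\sB)^{12}}{(\log\log \sB)^2},
$$
whereas the predicted order of growth is $\sB\log(\sB)^{11}$.
\end{enumerate}
\end{theo}

The anticanonical classes of $X$ and $X'$ are not nef, and our results do not decide
the conjecture for Fano varieties.

Both surfaces are conic bundles over $\bP^1$ with an action of $\bG_m$ and three singular
fibers, whose components have maximal multiplicities $4$, $4$, and $2$. A typical fiber, over a
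point $t$ of height $\sH(t)$, contains roughly $\sB/\sH(t)^2$ points. Now let $(x,y)$ be a rational point of
$$
\cE_d:\quad y^2=x^3+dx ,
$$
and take $t=x^2/d$. Then $t$ is close to a fourth power and $t+1$ to a square, and the
multiple components cancel the factor $\sH(t)^{-2}$ exactly, because
$\frac14+\frac14+\frac12=1$. Every rational point of $\cE_d$ of moderate height therefore
contributes about $\sB$ points. One curve $\cE_d$ accounts only for a thin set, but $d$
may vary. Twists of rank $\ge 24$ give Theorem~\ref{thm:main2}. On $X'$ one fiber has
{\em two} components of multiplicity $4$, so each prime in the denominator of $x$
doubles the contribution. This gives Theorem~\ref{thm:main1}.

Counting fiber by fiber goes back to Batyrev and Tschinkel \cite{BT-cubic}. The use of a
very negative section to obtain a big anticanonical class over a base of Calabi--Yau type
appears in \cite{LT}; here the base is the orbifold $\bP^1$ of signature $(4,4,2)$.
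The link between such orbifolds and twists of elliptic curves is familiar from
generalized Fermat equations \cite{DG}, and our twists of large rank are of the kind studied by
Shioda \cite{Shioda}.

\

Section~\ref{sect:general} fixes terminology. We construct the surfaces in
Section~\ref{sect:conic} and analyze their covers in Section~\ref{sect:covers}.
Section~\ref{sect:heights} contains a uniform lower bound for the number of points in a fiber.
We deduce Theorem~\ref{thm:main1} in Section~\ref{sect:primitive} and
complete the proof of Theorem~\ref{thm:main2} in Section~\ref{sect:rank}.

\section{Generalities}
\label{sect:general}

\begin{defi}
\label{defi:ab}
Let $L$ be a big divisor on a smooth projective variety $Y$ of positive dimension, and let
$\Lambda_{\eff}(Y)\subset\NS(Y,\bR)$ be the pseudo-effective cone. Put
$$
a(Y,L)=\min\{a\in\bR \,\mid\, K_Y+aL\in\Lambda_{\eff}(Y)\}.
$$
Let $\cF(Y,L)$ be the set of linear functionals which are nonnegative on $\Lambda_{\eff}(Y)$ and
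vanish on $K_Y+a(Y,L)L$. They cut out the minimal supported face of $\Lambda_{\eff}(Y)$
containing this class. The codimension of that face is $b(Y,L)$.
\end{defi}

See \cite[Section 2]{HTT}. If a sum of pseudo-effective classes lies in a supported face, so does
each summand. Over a nonclosed field one uses Galois invariant classes. This leaves $a$
unchanged, and averaging over the Galois group shows that it can only decrease $b$.

A {\em thin map} is a morphism $f:Y\ra X$ of projective varieties which is generically finite
onto its image and is not birational onto $X$. A subset of $X(F)$ is {\em thin} if it is
covered by the sets $f(Y(F))$ for finitely many thin maps.

\begin{defi}
\label{defi:accum}
Let $L=-K_X$ be big, so that $a(X,L)=1$ and $b(X,L)=\rk\,\NS(X)$. Let $f:Y\ra X$ be a thin map,
with $Y$ smooth and geometrically integral and $f^*L$ big. We call $f$ {\em accumulating} if
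\begin{equation}
\label{eqn:ineq}
(a(Y,f^*L),b(Y,f^*L))\ge (a(X,L),b(X,L))
\end{equation}
in the lexicographic order and at least one of the following holds:
\begin{itemize}
\item the inequality is strict;
\item $f$ is not dominant, or $K_Y+f^*L$ has positive Iitaka dimension;
\item $f$ is {\em face contracting}, i.e., $f_*$ is not injective on $\cF(Y,f^*L)$.
\end{itemize}
The {\em geometric exceptional set} consists of the rational points of the augmented base
locus of $L$ and the sets $f(Y(F))$, for accumulating $f$.
\end{defi}

This is the recipe of \cite[Section 5]{LST}, applied to $-K_X$. The class $L$ is
{\em balanced} \cite[Section 3]{HTT} if, for the resolution $f$ of any uniruled proper
subvariety not contained in a fixed proper closed subset, $f^*L$ is big and \eqref{eqn:ineq} fails.

By resolution of singularities, a thin set is contained in a set of the form
\begin{equation}
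\label{eqn:thin}
Z_0(F)\cup f_1(Y_1(F))\cup\dots\cup f_s(Y_s(F)),
\end{equation}
where $Z_0\subsetneq X$ is closed, the $Y_j$ are smooth and geometrically integral, and the
$f_j$ are dominant of degree $\ge 2$. We avoid such sets by the standard local argument
(cf.~\cite[Chapter 3]{Serre-topics}).

\begin{lemm}
\label{lemm:local}
Let $f:Y\ra V$ be a morphism of projective varieties over $F$. Suppose that the fiber over
$x\in V(F)$ is the spectrum of a field of degree $\ge 2$. Then for infinitely many finite places
$v$, some neighborhood of $x$ in $V(F_v)$ is disjoint from $f(Y(F_v))$.
\end{lemm}

\begin{proof}
A transitive permutation group of degree $\ge2$ contains an element without fixed points.
By Chebotarev's theorem, the fiber has no $F_v$-point for infinitely many $v$.
Finally, $f(Y(F_v))$ is compact.
\end{proof}

\begin{coro}
\label{coro:open}
If $X$ is smooth and $F$-rational and $\Omega\subset X(F)$ is thin, there are a finite set $S$
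of finite places and a nonempty open subset of $\prod_{v\in S}X(F_v)$ disjoint from $\Omega$.
\end{coro}

\begin{proof}
Hilbert's irreducibility theorem provides a rational point outside $Z_0$ to which
Lemma~\ref{lemm:local} applies for each $f_j$ in \eqref{eqn:thin}.
\end{proof}

\section{Conic bundles}
\label{sect:conic}

Let $t$ be the coordinate on $\bP^1$ and $\cA=\{0,\infty,-1\}$. Put
$$
u_0=t,\quad u_\infty=1/t,\quad u_{-1}=t+1,\qquad m_0=m_\infty=4,\quad m_{-1}=2,
$$
so that
\begin{equation}
\label{eqn:euclid}
\sum_{\alpha\in\cA}\left(1-\frac1{m_\alpha}\right)=2 .
\end{equation}
To each $\alpha\in\cA$ we attach a chain of vectors in $\bZ^2$:
$$
\begin{array}{ll}
\alpha=-1: & (1,1),\ (2,3),\ (1,2);\\
\alpha=0,\infty: & (1,1),\ (4,5),\ (3,4),\ (2,3),\ (1,2).
\end{array}
$$
Put $(0,-1)$ before the chain and $(0,1)$ after it. Consecutive vectors form bases of $\bZ^2$,
so we obtain a regular fan supported on a half-plane. Let $T_\alpha$ be the associated toric
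surface, with torus coordinates $(u_\alpha,z)$. A vector $(m_E,l_E)$ of the chain corresponds
to a curve $E$ along which $u_\alpha$ and $z$ have orders $m_E$ and $l_E$.
The morphism $u_\alpha:T_\alpha\ra\bA^1$ is proper, and over $\bG_m$ it is the trivial
$\bP^1$-bundle with coordinate $z$.

Use $T_\alpha$ to extend $(\bP^1\setminus\cA)\times\bP^1$ over a neighborhood of each
$\alpha$. The result is a smooth surface
$$
\pi:X\ra\bP^1 .
$$
The surface $X'$ is defined in the same way, with the chain at $\infty$ replaced by
$$
(1,1),\ (4,5),\ (3,4),\ (2,3),\ (3,5),\ (4,7),\ (1,2).
$$
The points of $\cA$ stay distinct modulo every prime, so the construction gives smooth proper
models over $\bZ$. Each chain arises from the single vector $(1,1)$ by repeatedly
inserting the sum of two neighbors in the fan. Thus $X$ is a Hirzebruch surface blown up
ten times at rational points, and $X'$ is obtained from $X$ by two more blowups.
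Both are projective and rational, of Picard ranks $12$ and $14$.

On either surface, let $\Sigma_0$ and $\Sigma_\infty$ be the sections $z=0$ and $z=\infty$,
let $\Phi$ be the class of a fiber, and let $Z$ be the union of the two sections and the three
singular fibers. The group $\bG_m$ acts by scaling $z$. Its invariant curves are
$\Sigma_0$, $\Sigma_\infty$, and the components of fibers. Let $\xi=z\partial_z$ be the
corresponding vector field.

\begin{prop}
\label{prop:basic}
On both $X$ and $X'$, the anticanonical class is
\begin{equation}
\label{eqn:K}
L=\Sigma_0+\Sigma_\infty+2\Phi+\sum_E(1-m_E)E,
\end{equation}
where $E$ runs over the components of the singular fibers. It is big, with augmented base locus
contained in $Z$. If $f$ is a nonconstant map from a smooth projective curve $Y$ with image not
in $Z$, then $f^*L$ is big, $a(Y,f^*L)\le 1$, and $b(Y,f^*L)=1$. In particular, $L$ is balanced.
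\end{prop}

\begin{proof}
On $T_\alpha$, the bivector $\xi\wedge u_\alpha\partial_{u_\alpha}$ vanishes to order one along
each toric divisor. Since $\partial_t$ has a double zero at $\infty$, the divisor of
$\xi\wedge\partial_t$ is \eqref{eqn:K}. Adding
$\mathrm{div}(z)=\Sigma_0-\Sigma_\infty+\sum l_EE$, we find
$$
L=2\Sigma_0+2\Phi+\sum_E(1+l_E-m_E)E .
$$
The curves $\Sigma_0$ and $E$ generate the Picard group, and all coefficients are positive, as
$l_E\ge m_E$. So $L$ is the sum of an ample $\bQ$-divisor and an effective $\bQ$-divisor
supported on $Z$. This proves the claims about bigness.

If $f(Y)$ is a smooth fiber, then $K_Y+f^*L$ is the ramification divisor of $Y\ra f(Y)$.
Otherwise $f(Y)$ is not invariant, and $\xi\wedge df$ is a nonzero section of $K_Y+f^*L$.
In both cases $a(Y,f^*L)\le1$. Clearly $b=1$ on a curve.
\end{proof}

A smooth rational surface with big anticanonical class has finitely generated Cox ring
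\cite{TVV}. By \cite{HS}, the Cox ring of $X$ has $15$ generators and the single relation
$$
x_1x_2^4x_3^3x_4^2x_5+y_1y_2^4y_3^3y_4^2y_5=z_1z_2^2z_3;
$$
we will not need this presentation.

\begin{rema}
\label{rema:lc}
We have $\Sigma_0^2=-6$, so $L\cdot\Sigma_0=-4$. On $X$, the curve $\Sigma_0$ meets three chains
of $(-2)$-curves, of lengths $3$, $3$, and $1$. Together they form the resolution graph of a
singularity which is log canonical but not log terminal. In this sense $X$ lies just outside
the class of log Fano surfaces.
\end{rema}

\section{Covers}
\label{sect:covers}

In this section we work over $\bC$. Let $f:Y\ra X$ be a dominant morphism from a smooth
projective surface. Then $K_Y+f^*L$ is the class of the ramification divisor $R$. This is an
effective divisor whose support is the locus where $f$ is not \'etale, and so includes all curves
contracted by $f$. Hence $a(Y,f^*L)\le1$, with equality exactly when $R$ is not big.

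\begin{lemm}
\label{lemm:zariski}
If $R$ is not big, then either $b(Y,f^*L)=1$ or the intersection matrix of the components of $R$ is
negative definite.
\end{lemm}

\begin{proof}
Let $R=P+N$ be the Zariski decomposition. If $P=0$ we are in the second case. Otherwise
$P^2=P\cdot R=0$, and $P\cdot K_Y=-P\cdot f^*L<0$. By Riemann--Roch, some multiple of $P$ has
a nonzero moving part. This part is orthogonal to $P$, so by the Hodge index theorem it is
numerically proportional to $P$. Thus $P$ is proportional to the fiber class of a fibration of
$Y$ over a curve. The general fiber is $\bP^1$, since $P\cdot K_Y<0$. Every supported face
containing $R$ contains $P$, hence all components of fibers, and these span a hyperplane.
\end{proof}

\begin{lemm}
\label{lemm:equiv}
If the components of $R$ have negative definite intersection matrix, then every curve on $X$
which ramifies in $\bC(Y)$ is $\bG_m$-invariant.
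\end{lemm}

\begin{proof}
Put $Y^\circ=Y\setminus R$. For every divisor $D$ on $Y$, the space $\rH^0(Y^\circ,D)$ is finite
dimensional. Indeed, if a section has polar divisor $G$, supported on $R$, then its divisor of
zeros has no component in common with $G$. So $(D+G)\cdot G\ge0$, and negative definiteness
bounds $G$.

Let $M$ be an ample $\bG_m$-linearized line bundle on $X$. As $f$ is \'etale on $Y^\circ$, the
vector field $\xi$ acts as a derivation of the graded ring
$$
\bigoplus_{k\ge0}\rH^0(Y^\circ,f^*M^{k}).
$$
The graded pieces are finite dimensional, so we may form the automorphisms $\exp(s\xi)$,
$s\in\bC$. They extend the action of $e^s\in\bG_m$ on the section ring of $M$. Since $f^*M$ is
big, the quotients of elements of equal degree form the field $\bC(Y)$. Thus the action of each
element of $\bG_m(\bC)$ on $\bC(X)$ extends to $\bC(Y)$. It follows that $\bG_m$ permutes the
finitely many ramified curves. Being connected, it preserves each of them.
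\end{proof}

\begin{prop}
\label{prop:covers}
If $a(Y,f^*L)=1$, then $b(Y,f^*L)\le12$. If equality holds, then $R$ has Iitaka dimension zero
and $f$ is not face contracting.
\end{prop}

\begin{proof}
By Lemma~\ref{lemm:zariski}, we may assume that the intersection matrix of the components of $R$
is negative definite. Then $R$ has Iitaka dimension zero, and its components are linearly
independent in $\NS(Y,\bR)$. Let $\langle R\rangle$ be their span. We have
$$
b(Y,f^*L)\le\dim\NS(Y,\bR)/\langle R\rangle .
$$

Let $Y\ra C\ra\bP^1$ be the Stein factorization of $\pi\circ f$. Write $n$ for the degree of
$C\ra\bP^1$ and $e_c$ for its ramification index at $c\in C$. By Lemma~\ref{lemm:equiv} and
purity, the normalization $\bar Y$ of $X$ in $\bC(Y)$ is \'etale over $U\times\bG_m$, for some
dense open $U\subset\bP^1$. So the general fiber of $Y\ra C$ is a $\bP^1$, mapping to a fiber of
$\pi$ by $z\mapsto z^k$ for some $k\ge1$.

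Let $r_c$ be the number of components of the fiber $Y_c$ which are not in $R$. We have $r_c\ge1$,
since $Y_c^2=0$. Let $h$ be the number of components of $R$ dominating $C$. The rank of $\NS(Y)$
is $2$ plus the number of fiber components in excess of one per fiber. Therefore
\begin{equation}
\label{eqn:count}
\dim\NS(Y,\bR)/\langle R\rangle=2-h+\sum_{c\in C}(r_c-1).
\end{equation}

Suppose that $c$ lies over $t\in\bP^1$. We claim that $r_c$ is at most the number of components
$E$ of $X_t$ whose multiplicity is divisible by $e_c$. A component $E'$ of $Y_c$ outside $R$ maps
onto some $E$, and $f$ is \'etale at its generic point. So the multiplicity of $E$ in $X_t$ is
$e_c$ times that of $E'$ in $Y_c$. It remains to see that $c$ and $E$ determine $E'$. Over a
small disc $\Delta$ around $t$, the surface $X$ is an open part of a toric surface.
The part of $\bar Y$ near $c$ which lies over $\Delta^*\times\bG_m$ is a connected \'etale cover.
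It corresponds to a sublattice of finite index in $\pi_1(\Delta^*\times\bG_m)=\bZ^2$. Hence, near
$c$, the surface $\bar Y$ is toric, given by the same fan and this sublattice. In particular it has
exactly one divisor over each $E$. This proves the claim.

For $t\notin\cA$, the claim gives $e_c=r_c=1$. For $c$ over $\alpha\in\cA$, put
$\delta_c=1-e_c/m_\alpha$. The multiplicities in the singular fibers are $1,4,3,2,1$ and $1,2,1$,
so the possibilities are:
$$
\begin{array}{c|cccc|cc}
(m_\alpha,e_c) & (4,1) & (4,2) & (4,3) & (4,4) & (2,1) & (2,2)\\
\hline
\delta_c & 3/4 & 1/2 & 1/4 & 0 & 1/2 & 0\\
\text{bound for } r_c-1 & 4 & 1 & 0 & 0 & 2 & 0
\end{array}
$$
If $C$ has $s$ points over $\cA$, then $\sum_c\delta_c=s-n$, because $\sum 1/m_\alpha=1$.
By the Riemann--Hurwitz formula, $s-n=2-2g(C)$. Hence
$$
\sum_c\delta_c\le2 .
$$
Let $p\le 2$ be the number of points of type $(4,1)$. Every other point contributing to
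\eqref{eqn:count} has $\delta_c=1/2$ and contributes at most $2$. For $p=0,1,2$ there are at most
$4,2,1$ such points, so $\sum(r_c-1)$ is at most $8,8,10$, respectively. This proves
$b(Y,f^*L)\le12$.

Suppose that equality holds. Then $h=0$, so $k=1$. There are two points of type $(4,1)$ and one of
type $(2,1)$, and all other points over $\cA$ have $e_c=m_\alpha$. The fiber over $-1$ shows that
$n$ is odd. Hence there is exactly one point $c_\alpha$ with $e_{c_\alpha}=1$ over each
$\alpha\in\cA$, and $r_c=1$ for all other $c\in C$.

Consider the image of $f^*\NS(X,\bR)$ in $\NS(Y,\bR)/\langle R\rangle$. It contains the class of a
fiber, and so all components of the fibers $Y_c$ with $r_c=1$. It contains the class of
$f^*\Sigma_0$, which is a section modulo $\langle R\rangle$. Finally, let $E'$ be a component of
$Y_{c_\alpha}$ outside $R$, with image $E$. Every other component of $f^*E$ lies in $R$ or in a
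fiber with $r_c=1$, so the image contains $E'$. We conclude that
$$
\NS(Y,\bR)=f^*\NS(X,\bR)+\langle R\rangle .
$$
The elements of $\cF(Y,f^*L)$ vanish on $\langle R\rangle$, so they are determined by their images
under $f_*$.
\end{proof}

Propositions~\ref{prop:basic} and~\ref{prop:covers} prove part (1) of Theorem~\ref{thm:main2}.
Indeed, $b(X,L)=12$ over every number field, while $b(Y,f^*L)$ is at most its geometric value.

\begin{exam}
\label{exam:lattes}
The two blowups leading to $X'$ destroy this bound. For odd $n$, multiplication by $n$ on
$\cE_1$ induces a Latt\`es map $\varphi_n:\bP^1\ra\bP^1$ in the coordinate $t=x^2$. It fixes each
$\alpha\in\cA$ and is unramified there. It has index $m_\alpha$ at the other preimages of $\alpha$,
and no further ramification. Let $Y_n$ be a resolution of the base change of $X'$ by
$\varphi_n$. Its ramification divisor is vertical and contains no full fiber, so its components
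span a supported face \cite[Section 2]{HTT}. Thus $a=1$, and $b$ is given by \eqref{eqn:count}.
Each ramified point over $\infty$ has $r_c=2$, so
$$
b(Y_n,f^*L)=14+(n^2-1)/4 .
$$
Over $\bQ$, the last term is replaced by the number of Galois orbits of these points. There is at
least one orbit for each divisor $n'>1$ of $n$, so $b$ is unbounded over $\bQ$ as well.
\end{exam}

\section{Heights on fibers}
\label{sect:heights}

Let $F$ be a number field. We normalize the absolute values $|\cdot|_v$ so that the product formula
holds, and put $h(t)=\sum_v\log^+|t|_v$. A finite place $v$ has prime ideal $\fp_v$, of norm $q_v$,
and we also write $v$ for the valuation onto $\bZ$. We need a form of Schanuel's lower bound with
local conditions, in which the dependence on these conditions is polynomial.

\begin{lemm}
\label{lemm:count}
Fix a finite set $S$ of finite places and nonempty open sets $W_v\subset F_v^\times$, $v\in S$.
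There are $c,C>0$ with the following property. Let $Q$ be a finite set of finite places disjoint
from $S$. Let $l_v\in\bZ$, for $v\in Q$, and $r_v>0$, for $v\mid\infty$. Put
$$
\Delta=\prod_{v\in Q}q_v^{1+|l_v|}\prod_{v\mid\infty}\max(r_v,r_v^{-1}),\qquad
\varrho=\prod_{v\in Q}(1-q_v^{-1}).
$$
If $T\ge(2\Delta)^C$, then at least $c\varrho^2T$ elements $z\in F^\times$ satisfy
$$
z\in W_v\ \ (v\in S),\qquad v(z)=l_v\ \ (v\in Q),\qquad
r_v/2\le|z|_v\le2r_v\ \ (v\mid\infty),
$$
and $\prod q_v^{|v(z)|}\le T$, the product being over the finite places outside $S\cup Q$.
\end{lemm}

\begin{proof}
Let $n=[F:\bQ]$. Choose nonzero $x_0,y_0\in\cO_F$ with $x_0/y_0\in W_v$ for all $v\in S$. Choose
an ideal $\fm$ supported on $S$ such that $x\equiv x_0$, $y\equiv y_0 \pmod{\fm}$ implies
$v(x)=v(x_0)$, $v(y)=v(y_0)$, and $x/y\in W_v$, for $v\in S$. Fix a convex neighborhood $D$ of $1$
in $F\otimes\bR$ so small that $1/2\le|x/y|_v\le2$ for $x,y\in D$ and $v\mid\infty$.
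Choose $\zeta\in F\otimes\bR$ with $|\zeta|_v=r_v$, and put
$$
r=\prod_{v\mid\infty}r_v,\qquad
\fa=\prod_{v\in Q}\fp_v^{\max(l_v,0)},\qquad \fb=\prod_{v\in Q}\fp_v^{\max(-l_v,0)} .
$$
Define $\lambda>0$ by $T=4^n\lambda^{2n}r/\rN(\fa\fb)$.

We count pairs $(x,y)\in\cO_F^2$ such that
\begin{itemize}
\item $x\in\lambda\zeta D$, $x\equiv x_0\pmod{\fm}$, and $v(x)=v(\fa)$ for $v\in Q$;
\item $y\in\lambda D$, $y\equiv y_0\pmod{\fm}$, and $v(y)=v(\fb)$ for $v\in Q$;
\item $x$ and $y$ have no common prime factor outside $S\cup Q$.
\end{itemize}
For such a pair $|\rN(xy)|/\rN(\fa\fb)\le T$, so $z=x/y$ has the required properties.
Two pairs with the same quotient differ by a unit with bounded archimedean absolute values.
So each $z$ arises $O(1)$ times.

A nonzero ideal $\fc$ has a fundamental domain in $F\otimes\bR$ of diameter $O(\rN\fc^{1/n})$.
Hence the number of points of a coset of $\fc$ in a convex set of diameter $\le\ell$ is the ratio of
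the volume to the covolume, up to $O(1+(\ell^n/\rN\fc)^{1-1/n})$. Let $\fd$ be an ideal prime to
$S\cup Q$ with $\rN\fd\le(2\lambda)^n$; no ideal of larger norm divides $y$. By
inclusion--exclusion over the at most $\Delta$ subsets of $Q$, the numbers of $x\in\fd$ and of
$y\in\fd$ satisfying the first and the second condition are, respectively,
$$
\frac{\kappa\varrho\, r\lambda^n}{\rN(\fa\fd)}\quad\text{and}\quad
\frac{\kappa\varrho\,\lambda^n}{\rN(\fb\fd)},\qquad\text{up to}\quad
O\bigl(\Delta^{n+1}(\lambda^n/\rN\fd)^{1-1/n}\bigr).
$$
Here $\kappa>0$ depends only on $F$, $D$, and $\fm$. By M\"obius inversion over $\fd$, the number of
pairs is
$$
4^{-n}\kappa^2\varrho^2\,T\prod_{v\notin S\cup Q,\ v\nmid\infty}(1-q_v^{-2})
+O\bigl(\Delta^{2n+2}\lambda^{2n-1}\log\lambda\bigr).
$$
The product is at least $\zeta_F(2)^{-1}$, and $\varrho^2T\ge\lambda^{2n}/\Delta^3$.
Since $\lambda^{2n}\ge T/(4^n\Delta)$, the first term dominates if $C$ is large.
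\end{proof}

For $d\in F^\times$, consider the elliptic curve $\cE_d:y^2=x^3+dx$ and the map
$$
\tau:\cE_d\ra\bP^1,\qquad (x,y)\mapsto x^2/d .
$$
Geometrically, $\tau$ is independent of $d$. It is the quotient by $\mu_4$, branched over $\cA$
with indices $m_\alpha$.

\begin{lemm}
\label{lemm:val}
Let $P\in\cE_d(F)$ and $t=\tau(P)\notin\cA$. If $v(d)=0$ and $v(u_\alpha(t))>0$, then
$m_\alpha$ divides $v(u_\alpha(t))$.
\end{lemm}

\begin{proof}
If $v(x)>0$ then $v(x)=2v(y)$, and if $v(x)<0$ then $3v(x)=2v(y)$. In both cases $4$ divides
$v(t)=2v(x)$. If $v(t+1)>0$, then $v(x)=0$, and $t+1=y^2/(dx)$ has even valuation.
\end{proof}

We write points outside $Z$ as pairs $(t,z)$.

\begin{prop}
\label{prop:fiber}
Fix an anticanonical height on $X$ or $X'$, an element $d\in F^\times$, and a finite set $S$ of
finite places containing those with $v(d)\neq0$. For $v\in S$, fix nonempty compact open sets
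$V_v\subset F_v\setminus\{0,-1\}$ and $W_v\subset F_v^\times$. There are $c,C>0$ with the
following property.

Let $t\in\tau(\cE_d(F))\setminus\cA$ lie in $V_v$ for all $v\in S$, and let
$\log\sB\ge C(1+h(t))$. Then the number of $z\in F^\times$ with $z\in W_v$ for all $v\in S$ and
$\sH(t,z)\le\sB$ is at least
$$
\frac{c\,\sB}{(\log\log\sB)^2}\ \text{ on }X,\qquad\qquad
\frac{c\,2^{\omega(t)}\,\sB}{(\log\log\sB)^2}\ \text{ on }X' .
$$
Here $\omega(t)$ is the number of finite places $v\notin S$ with $v(t)<0$.
\end{prop}

\begin{proof}
All implied constants are independent of $t$, $z$, and $\sB$. For each component $D$ of $Z$, let
$\lambda_{D,v}$ be local Weil functions, defined at the finite places by the model over $\bZ$.
By \eqref{eqn:K},
\begin{equation}
\label{eqn:height}
\log\sH(t,z)=2h(t)+\sum_v\lambda_v(t,z)+O(1),
\end{equation}
where
$$
\lambda_v=\lambda_{\Sigma_0,v}+\lambda_{\Sigma_\infty,v}+\sum_E(1-m_E)\lambda_{E,v}.
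$$
Put $k_{\alpha,v}=\log^+|u_\alpha(t)|_v^{-1}$, so that $\sum_vk_{\alpha,v}=h(t)+O(1)$ for each $\alpha$.

Let $Q$ be the set of finite places $v\notin S$ such that $v(u_\alpha(t))>0$ for some, necessarily
unique, $\alpha\in\cA$. For each $v\in Q$ choose a component $E$ of multiplicity $m_\alpha$ in the
fiber over $\alpha$, and put
$$
l_v=l_E\cdot v(u_\alpha(t))/m_\alpha .
$$
This is an integer, by Lemma~\ref{lemm:val}. On $X$ there is one choice of $(l_v)_{v\in Q}$.
On $X'$ the vectors $(4,5)$ and $(4,7)$ at $\infty$ give $2^{\omega(t)}$ distinct choices.
For $v\mid\infty$ put
$$
\log r_v=-\tfrac54k_{0,v}-\tfrac54k_{\infty,v}-\tfrac32k_{-1,v} .
$$
Let $z$ satisfy the conditions of Lemma~\ref{lemm:count} for these data and some $T$. We claim that
\begin{equation}
\label{eqn:local}
\lambda_v(t,z)=-\sum_{\alpha\in\cA}\left(1-\frac1{m_\alpha}\right)k_{\alpha,v}+
\begin{cases}
O(1) & \text{if $v\in S$ or $v\mid\infty$,}\\
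0 & \text{if $v\in Q$,}\\
|v(z)|\log q_v & \text{otherwise.}
\end{cases}
\end{equation}
For $v\in S$, the point lies in a fixed compact set disjoint from $Z$. In the last case it reduces
into a smooth fiber, and only $\Sigma_0$ and $\Sigma_\infty$ contribute.

For the remaining places we use toric charts. Let $E\subset T_\alpha$ correspond to $(m,l)$.
The union of the torus and the open orbit of $E$ is $\bA^1\times\bG_m$, with monomial coordinates
$\chi$ and $\chi'=z^m/u_\alpha^l$. In this chart $E=\{\chi=0\}$, and $\chi^m/u_\alpha$ is a power
of $\chi'$. Let $v\in Q$, and let $E$ be the chosen component. Then $v(\chi')=0$ and
$v(\chi)=v(u_\alpha(t))/m_\alpha$. So the reduction of $(t,z)$ lies on $E$ and on no other component
of $Z$, and $\lambda_{E,v}=k_{\alpha,v}/m_\alpha$, as claimed.

Now let $v\mid\infty$. If $|u_\alpha(t)|_v\ge1/10$ for all $\alpha$, then $(t,z)$ lies in a fixed
compact set disjoint from $Z$. Otherwise $|u_\alpha(t)|_v<1/10$ for exactly one $\alpha$, and
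$k_{\beta,v}=O(1)$ for $\beta\ne\alpha$. Let $E$ be the component over $\alpha$ with vector
$(4,5)$, or $(2,3)$ if $\alpha=-1$. The choice of $r_v$ gives $|\chi'|_v\asymp1$. So $(t,z)$ lies in
a fixed compact set meeting no component of $Z$ other than $E$, and
$\lambda_{E,v}=k_{\alpha,v}/m_\alpha+O(1)$. This proves \eqref{eqn:local}.

Substitute \eqref{eqn:local} into \eqref{eqn:height}. By \eqref{eqn:euclid} the terms $h(t)$
cancel, and
$$
\sH(t,z)\le C_1T ,
$$
for a constant $C_1\ge 1$. Take $T=\sB/C_1$. Since $\log\Delta\ll1+h(t)$, Lemma~\ref{lemm:count}
applies if $C$ is large. Then $\prod_{v\in Q}q_v\le\sB$, so $\varrho\gg1/\log\log\sB$ by
Mertens' theorem for $F$. Different choices of $(l_v)$ give disjoint sets of $z$, and the proposition follows.
\end{proof}

The conditions $\tau(P)\in V_v$ are easy to maintain. Each group $\cE_d(F_v)$, $v\in S$, is profinite.
So if $\tau(P_0)\in V_v$ for all $v\in S$, there is an integer $M\ge1$ such that
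\begin{equation}
\label{eqn:coset}
\tau\bigl(P_0+M\cE_d(F)\bigr)\subset V_v\qquad\text{for all } v\in S .
\end{equation}
We also recall that $h(\tau(P))$ is, up to $O(1)$, a positive multiple of the canonical height of $P$.

\section{Primitive divisors}
\label{sect:primitive}

We use the elliptic analogue of Zsigmondy's theorem, due to Silverman \cite{Silverman} over $\bQ$
and to Cheon and Hahn \cite{CH} in general. It states that if $P$ is a point of infinite order on an elliptic
curve over $F$, then for every sufficiently large integer $k$ there is a place of good reduction
at which $P$ reduces to a point of order exactly $k$.

\begin{theo}
\label{thm:open}
Let $S$ be a finite set of finite places of $F$, and let $U$ be a nonempty open subset of
$\prod_{v\in S}X'(F_v)$. For all large $\sB$, the number $\sN(X'(F)\cap U,\sB)$ is at least the
right side of \eqref{eqn:super}.
\end{theo}

\begin{proof}
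The set $U$ contains a product $\prod V_v\times W_v$ as in Proposition~\ref{prop:fiber}. By weak
approximation, infinitely many $t_0\in F\setminus\{0,-1\}$ lie in all $V_v$. For such $t_0$, put
$$
d=t_0(t_0+1)^2,\qquad P_0=\bigl(t_0(t_0+1),\ t_0(t_0+1)^2\bigr)\in\cE_d(F).
$$
Then $\tau(P_0)=t_0$. The images of the torsion points of $\cE_d(\bar F)$ under $\tau$ form a set
of bounded absolute height which does not depend on $d$. So we may choose $t_0$ such that $P_0$ has
infinite order. Add to $S$ the places with $v(2d)\neq0$, choosing $V_v\ni t_0$ and $W_v$
arbitrarily at the new places. Let $M$ be as in \eqref{eqn:coset}.

Let $n_k$ be the product of the first $k$ primes congruent to $1$ modulo $M$, and put
$t_k=\tau(n_kP_0)$, for $k\ge 1$. Then $t_k\in V_v$ for $v\in S$, and $h(t_k)\ll n_k^2$. If $v\notin S$ and the
order of $P_0$ modulo $v$ divides $n_k$, then $v(t_k)<0$. All but $O(1)$ of the $2^k$ divisors of
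$n_k$ occur as such orders, so
$$
\omega(t_k)\ge2^k-O(1).
$$
By Proposition~\ref{prop:fiber}, there is a constant $C'$ such that
$$
\sN(X'(F)\cap U,\sB)\gg\frac{2^{2^k}\,\sB}{(\log\log\sB)^2}
\qquad\text{whenever } C'n_k^2\le\log\sB .
$$
The prime number theorem for arithmetic progressions gives $\log n_k\sim k\log k$. So the largest
admissible $k$ satisfies
$$
k\sim\frac{\log\log\sB}{2\log\log\log\sB}.
$$
It remains to note that $\frac12\log2>\frac13$.
\end{proof}

Together with Corollary~\ref{coro:open}, this proves Theorem~\ref{thm:main1}.
Theorem~\ref{thm:open} extends at once to $X'\times\bP^{n}$: fix a suitable rational point
of the second factor. Hence \eqref{eqn:super} holds for these products too.

\section{Twists of large rank}
\label{sect:rank}

We need twists $\cE_d$ of large rank which no thin set can capture. They come from the smooth
projective curve
$$
\cC:\quad w^4=1+u^{24}.
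$$
Let $\sigma(u,w)=(u,iw)$, and let $\iota(x,y)=(-x,iy)$ on $\cE_1$. Then
$\cE_1(\bC)\simeq\bC/\bZ[i]$, with $\iota$ acting as multiplication by $i$. Fix a point
$c_0\in\cC$ with $w=0$. Let $\Lambda$ be the $\bZ[i]$-module of morphisms $P:\cC\ra\cE_1$ with
$P(c_0)=0$ and $P\circ\sigma=\iota\circ P$. It embeds into
$\mathrm{Hom}(\mathrm{Jac}(\cC),\cE_1)$, so it is finitely generated, and its elements are all
defined over one number field $F_0$. If $P=(x,y)\in\Lambda$, then $w^2x$ and $w^3y$ are
$\sigma$-invariant. This gives an embedding
$$
\Lambda\hookrightarrow\cE_{1+u^{24}}(F_0(u)),\qquad P\mapsto P(u)=(w^2x,w^3y).
$$

\begin{lemm}
\label{lemm:rank}
The group $\Lambda$ has rank at least $24$. It contains an element $P_1$ which induces a
surjection $\rH_1(\cC,\bZ)\ra\rH_1(\cE_1,\bZ)$.
\end{lemm}

\begin{proof}
We decompose cohomology into characters, as in \cite{Shioda}. The curve $\cC$ has genus $33$,
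and the forms
$$
\omega_{j,k}=u^{j-1}w^{-k}\,du,\qquad 1\le k\le3,\quad 1\le j\le 6k-1,
$$
are a basis of the holomorphic differentials. An element $(\zeta,\eta)$ of $\mu_{24}\times\mu_4$,
acting by $(u,w)\mapsto(\zeta u,\eta w)$, multiplies $\omega_{j,k}$ by $\zeta^j\eta^{-k}$.
The subspace of $\rH^1(\cC,\bC)$ on which $\sigma$ acts by $i$ is spanned by the
$\omega_{j,3}$, with characters $\zeta^j\eta$, $1\le j\le17$, and the $\bar\omega_{j,1}$, with
characters $\zeta^{24-j}\eta$, $1\le j\le5$. These characters are distinct. The set
$$
J=\{1,5,13,17\}\cup\{2,10\}\cup\{3,15\}\cup\{8,16\}\cup\{6\}\cup\{12\}\subset\bZ/24\bZ
$$
is stable under multiplication by $1,5,13,17$, which are the units congruent to $1$ modulo $4$.
So the set of characters $(\zeta^j\eta)^{\pm1}$, $j\in J$, is Galois stable, and
$$
\bigoplus_{j\in J}\bigl(\bC\,\omega_{j,3}\oplus\bC\,\bar\omega_{j,3}\bigr)
$$
is a rational sub-Hodge structure of $\rH^1(\cC,\bC)$. It defines a quotient $A$ of
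$\mathrm{Jac}(\cC)$, with connected kernel, of dimension $12$. On the tangent space of $A$,
$\sigma$ acts as the scalar $i$. The period lattice of $A$ is therefore a free $\bZ[i]$-module, and
$A\simeq\cE_1^{12}$, with $\sigma$ acting by $\iota$ on each factor. Composing the projections with the
Abel--Jacobi map based at $c_0$, we obtain $12$ elements of $\Lambda$ which are independent over $\bZ[i]$.

For nonzero $P\in\Lambda$, the image of $\rH_1(\cC,\bZ)$ is a nonzero ideal $(\gamma)$ of $\bZ[i]$.
So $P=\gamma P_1$, for a unique morphism $P_1$ with $P_1(c_0)=0$. The maps $P_1\circ\sigma$ and
$\iota\circ P_1$ are lifts of $\iota\circ P$ which agree at $c_0$. Hence $P_1\in\Lambda$, and
$P_1$ is surjective on homology.
\end{proof}

Put $g(u)=\tau(P_1(u))\in F_0(u)$, a nonconstant function. Call a finite morphism $C\ra\bP^1$ from a
smooth geometrically integral curve an {\em orbifold cover} if it is unramified outside $\cA$ and
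its ramification indices over each $\alpha\in\cA$ divide $m_\alpha$.

\begin{lemm}
\label{lemm:curves}
Let $C\ra\bP^1$ be a finite morphism from a smooth geometrically integral curve over a number field
$F\supset F_0$.
\begin{enumerate}
\item If it is an orbifold cover, then its pullback by $g$ is geometrically irreducible.
\item If it is not, then for each $d\in F^\times$ only finitely many $P\in\cE_d(F)$ have
$\tau(P)$ in the image of $C(F)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The composition $\bC\ra\cE_1(\bC)\ra\bP^1(\bC)$ is the quotient by $\Pi=\bZ[i]\rtimes\mu_4$. This
is the fundamental group of the orbifold, and orbifold covers over $\bC$ correspond to finite
transitive $\Pi$-sets. Put $U=g^{-1}(\bP^1\setminus\cA)$. For (1) it suffices to show that
$\pi_1(U)\ra\Pi$ is surjective. The pullback to $U$ of the $\mu_4$-cover $\tau$ is an open subset
$\cC^\circ$ of $\cC$. It is connected, so $\pi_1(U)$ surjects onto $\mu_4$. The kernel is
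$\pi_1(\cC^\circ)$. It maps to $\bZ[i]=\pi_1(\cE_1)$ via $P_1$, and this map is surjective by
Lemma~\ref{lemm:rank}.

For (2), let $\Gamma$ be the normalization of a geometric component of $C\times_{\bP^1}\cE_d$.
It surjects onto $C$. If $\Gamma\ra\cE_d$ were \'etale, then $\Gamma$, and with it $C$, would be an
orbifold cover. So every $\Gamma$ has genus $\ge2$, and we conclude by Faltings' theorem
\cite{Faltings}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}, part (2)]
We may assume that $\Omega$ is the set \eqref{eqn:thin}. Let $Y_j\ra C_j\ra\bP^1$ be the Stein
factorization of $\pi\circ f_j$. We divide the indices $j$ into three types:
\begin{itemize}
\item[(i)] $C_j\ra\bP^1$ is an isomorphism;
\item[(ii)] $C_j\ra\bP^1$ is an orbifold cover of degree $\ge2$;
\item[(iii)] $C_j\ra\bP^1$ is not an orbifold cover.
\end{itemize}
For $u_0\in F$, put $d=1+u_0^{24}$, $P_0=P_1(u_0)\in\cE_d(F)$, and $t_0=g(u_0)=\tau(P_0)$.
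Each of the following holds for all $u_0$ outside a thin subset of $F$:
\begin{itemize}
\item $d\neq0$, $t_0\notin\cA$, and the fiber $X_{t_0}$ is not contained in $Z_0$;
\item $\cE_d(F)$ has rank $\ge24$, by Lemma~\ref{lemm:rank} and N\'eron's specialization theorem
\cite[Section 11.1]{Serre-MW};
\item for $j$ of type (i), the curve $f_j^{-1}(X_{t_0})$ is geometrically integral, of degree
$\ge2$ over $X_{t_0}$;
\item for $j$ of type (ii), the fiber of $C_j$ over $t_0$ is the spectrum of a field, by
Lemma~\ref{lemm:curves}(1) and Hilbert's irreducibility theorem.
\end{itemize}
Fix such a $u_0$. By Hilbert's theorem on $X_{t_0}$, there is a $z_0\in F^\times$ with
$(t_0,z_0)\notin Z_0$ such that, for $j$ of type (i), the fiber of $f_j$ over $(t_0,z_0)$ is the
spectrum of a field.

Apply Lemma~\ref{lemm:local} to $f_j$, for $j$ of type (i), and to $C_j\ra\bP^1$, for $j$ of type
(ii). We obtain a finite set $S$ and compact open neighborhoods $V_v$ of $t_0$ and $W_v$ of $z_0$,
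as in Proposition~\ref{prop:fiber}, such that the rational points in
$\prod_{v\in S}V_v\times W_v$ avoid $Z_0$ and the sets $f_j(Y_j(F))$ of types (i) and (ii).
Let $M$ be as in \eqref{eqn:coset}. By Lemma~\ref{lemm:curves}(2), for all but finitely many
$P\in P_0+M\cE_d(F)$ the fiber over $\tau(P)$ also avoids the sets $f_j(Y_j(F))$ of type (iii).

Let $C$ be the constant of Proposition~\ref{prop:fiber}. The group $M\cE_d(F)$ has rank $\ge24$,
and the canonical height is a quadratic form. So the number of $P\in P_0+M\cE_d(F)$ with
$$
C\bigl(1+h(\tau(P))\bigr)\le\log\sB
$$
is $\gg\log(\sB)^{12}$. At most four of them give the same fiber. With finitely many exceptions,
each of these fibers contains $\gg\sB/(\log\log\sB)^2$ rational points of height $\le\sB$ outside
$\Omega$. Summing over the fibers completes the proof.
\end{proof}

\begin{rema}
\label{rema:ranks}
We do not know whether the Asymptotic Formula fails for $X$ over $\bQ$. The last paragraph of the
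proof shows that if some $\cE_d(\bQ)$ has rank $r\ge1$, then every dense open subset of $X$ contains
$\gg\sB\log(\sB)^{r/2}/(\log\log\sB)^2$ rational points of height $\le\sB$. So the Asymptotic
Formula for $X$ over $\bQ$, with the closed exceptional set suggested by geometry, would imply that
all curves $y^2=x^3+dx$ over $\bQ$ have rank at most $22$.
\end{rema}

\begin{thebibliography}{TVAV11}

\bibitem[BM90]{BM}
V.~V. Batyrev and Yu.~I. Manin,
Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques,
{\em Math. Ann.} 286 (1990), 27--43.

\bibitem[BT96]{BT-cubic}
V.~V. Batyrev and Yu. Tschinkel,
Rational points on some Fano cubic bundles,
{\em C. R. Acad. Sci. Paris S\'er. I Math.} 323 (1996), 41--46.

\bibitem[BT98]{BT-toric}
V.~V. Batyrev and Yu. Tschinkel,
Manin's conjecture for toric varieties,
{\em J. Algebraic Geom.} 7 (1998), 15--53.

\bibitem[CH99]{CH}
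J. Cheon and S. Hahn,
The orders of the reductions of a point in the Mordell--Weil group of an elliptic curve,
{\em Acta Arith.} 88 (1999), 219--222.

\bibitem[CLT02]{CLT}
A. Chambert-Loir and Yu. Tschinkel,
On the distribution of points of bounded height on equivariant compactifications of vector groups,
{\em Invent. Math.} 148 (2002), 421--452.

\bibitem[DG95]{DG}
H. Darmon and A. Granville,
On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$,
{\em Bull. London Math. Soc.} 27 (1995), 513--543.

\bibitem[Fal83]{Faltings}
G. Faltings,
Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern,
{\em Invent. Math.} 73 (1983), 349--366.

\bibitem[FMT89]{FMT}
J. Franke, Yu.~I. Manin, and Yu. Tschinkel,
Rational points of bounded height on Fano varieties,
{\em Invent. Math.} 95 (1989), 421--435.

\bibitem[Gao23]{Gao}
R. Gao,
A Zariski dense exceptional set in Manin's conjecture: dimension 2,
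{\em Res. Number Theory} 9 (2023).

\bibitem[HS10]{HS}
J. Hausen and H. S\"u\ss,
The Cox ring of an algebraic variety with torus action,
{\em Adv. Math.} 225 (2010), 977--1012.

\bibitem[HTT15]{HTT}
B. Hassett, S. Tanimoto, and Yu. Tschinkel,
Balanced line bundles and equivariant compactifications of homogeneous spaces,
{\em Int. Math. Res. Not. IMRN} (2015), no.~15, 6375--6410.

\bibitem[LST22]{LST}
B. Lehmann, A.~K. Sengupta, and S. Tanimoto,
Geometric consistency of Manin's conjecture,
{\em Compos. Math.} 158 (2022), 1375--1427.

\bibitem[LT26]{LT}
B. Lehmann and S. Tanimoto,
A counterexample to Manin's Conjecture for almost Fano varieties,
arXiv:2611.08890, 2026.

\bibitem[Pey03]{Peyre03}
E. Peyre,
Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa,
{\em J. Th\'eor. Nombres Bordeaux} 15 (2003), 319--349.

\bibitem[Ser97]{Serre-MW}
J.-P. Serre,
{\em Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

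\bibitem[Ser08]{Serre-topics}
J.-P. Serre,
{\em Topics in Galois theory}, 2nd ed., A K Peters, 2008.

\bibitem[Shi86]{Shioda}
T. Shioda,
An explicit algorithm for computing the Picard number of certain algebraic surfaces,
{\em Amer. J. Math.} 108 (1986), 415--432.

\bibitem[Sil88]{Silverman}
J.~H. Silverman,
Wieferich's criterion and the $abc$-conjecture,
{\em J. Number Theory} 30 (1988), 226--237.

\bibitem[TBTT26]{TBTT}
R. Takloo-Bighash, S. Tanimoto, and Yu. Tschinkel,
Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces,
arXiv:2612.37749, 2026.

\bibitem[TVAV11]{TVV}
D. Testa, A. V\'arilly-Alvarado, and M. Velasco,
Big rational surfaces,
{\em Math. Ann.} 351 (2011), 95--107.

\end{thebibliography}

\end{document}
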